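# Equal and unequal multiplicative orders without the Riemann hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Schinzel–Wójcik problem for tuples of any length, unconditionally. In every Galois number field of large degree, every tuple satisfying an explicit independence condition consists of simultaneous primitive roots modulo infinitely many primes. Its orders also occur in every possible relative order. In an arbitrary number field, we determine which bounded vectors of indices occur infinitely often, for all tuples with entries outside a finitely generated subgroup.

## 1. Introduction

Let $K$ be a number field, $P$ a prime ideal, and $a\in K^\times$ a unit at $P$. Write $\operatorname{ord}_P a$ for the order of $a$ modulo $P$, and
$$\operatorname{ind}_P a=(\mathrm NP-1)/\operatorname{ord}_P a .$$

Just and Pollack [JP] leave three questions open.

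1. When do three or more numbers have the same order modulo infinitely many primes?
2. When is a pair $\alpha,\beta$ *order-dominant*, meaning that $\operatorname{ord}_p\alpha>\operatorname{ord}_p\beta$ infinitely often?
3. How far does the Schinzel–Wójcik theorem extend in number fields?

All three lead to one problem: which vectors $(\operatorname{ind}_Pa_1,\dots,\operatorname{ind}_Pa_k)$ occur infinitely often? The vector $(1,\dots,1)$ is the simultaneous form of Artin's primitive root problem.

### Previous results

This account is from memory, and my claims of novelty are relative to it.

* **Equal orders for pairs.** Schinzel and Wójcik [SW] treated all pairs in $\mathbb Q^\times\setminus\{\pm1\}$, and [JP] treated pairs of integers of an imaginary quadratic field. Pollack [Po] treated function fields, and pairs in number fields for which a suitable auxiliary prime can be found.
* **Order-dominance.** By [JP], the pair $A,2$ is order-dominant for all but $O(x/(\log x)^{1-\varepsilon})$ positive integers $A\le x$. Konyagin and Pollack [KP] gave a checkable sufficient condition, and showed that it holds for almost all integer pairs, with a power saving.
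* **Longer tuples.** The results I know assume Hypothesis H (Wójcik) or GRH (K. R. Matthews, Pappalardi–Susa, Järviniemi [J], Järviniemi–Perucca [JPe]).
* **Primitive roots.** Gupta–Murty [GM] and Heath-Brown [HB] showed that an unspecified member of a suitable finite set is a primitive root infinitely often. Narkiewicz [N], Harper–Murty [HM] and Murty–Petersen developed this method in number fields, notably for unit groups.

### Main results

Let $K/\mathbb Q$ be Galois of degree $n$, with group $G$. Call a tuple $a_1,\dots,a_k\in K^\times$ **generic** if, for every prime $\ell$, the $kn$ elements $\tau a_i$ $(\tau\in G)$ are linearly independent in $K^\times/K^{\times\ell}$.

**Theorem 1.** *For all $k,h\ge1$ there is $n_0(k,h)$ with the following property. Let $K/\mathbb Q$ be Galois of degree at least $n_0(k,h)$, let $a_1,\dots,a_k$ be generic, and let $1\le h_1,\dots,h_k\le h$. Then, for large $x$,*
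$$\#\{P:\ \mathrm NP\le x,\ \operatorname{ind}_Pa_i=h_i\text{ for all }i\}\gg \frac{x}{(\log x)^2}.$$

Taking all $h_i=1$ makes the $a_i$ simultaneous primitive roots. Taking $h=k$ gives every ordering of their orders. There are no unknown exceptions.

Genericity has a simple sufficient condition, satisfied by 100% of tuples of algebraic integers of $K$ (§3). As an example, $2-e^{2\pi i/r}$ is a primitive root modulo infinitely many prime ideals of $\mathbb Q(e^{2\pi i/r})$, for every sufficiently large prime $r$.

The second main theorem applies to every number field. Write $\mu_K$ for the group of roots of unity in $K$, and $w=|\mu_K|$.

**Theorem 2.** *Let $K$ be a number field of degree $n$, and let $k,h\ge1$. Put $M=(B!)^2$, where $B=\max(h,nw+1)$. There is a finitely generated subgroup $E\subset K^\times$ such that, for all $a_1,\dots,a_k\in K^\times\setminus E$ and $1\le h_i\le h$, the following are equivalent.*

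1. *Infinitely many $P$ satisfy $\operatorname{ind}_Pa_i=h_i$ for all $i$.*
2. *Some prime $P_0\nmid M$, at which all $a_i$ are units, satisfies $\gcd(\operatorname{ind}_{P_0}a_i,M)=h_i$ for all $i$.*

No independence is assumed. By Chebotarev's theorem, condition 2 is a finite check in the Galois group of $K(\mu_M,a_1^{1/M},\dots,a_k^{1/M})/K$.

**Corollary 3.** *Given $K,k,h$, there is a finitely generated $E\subset K^\times$ with the following property. Suppose $a_1,\dots,a_k\notin E$ are linearly independent in $K^\times/\mu_KK^{\times\ell}$ for every prime $\ell$. Then each index vector $(wh_1,\dots,wh_k)$ with $1\le h_i\le h$ occurs infinitely often.*

**Corollary 4.** *For each odd prime $\ell$ there is a finitely generated $E_\ell\subset\mathbb Q^\times$ such that $\alpha,\beta\in\mathbb Q^\times$ is order-dominant whenever $\alpha\notin E_\ell$ and $\alpha\notin\langle\beta\rangle\mathbb Q^{\times\ell}$.*

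*Consequently, uniformly in $\beta\in\mathbb Q^\times$, the pair $A,\beta$ is order-dominant for all but $O_\varepsilon(x^\varepsilon)$ positive integers $A\le x$.*

Thus only $x^{1+o(1)}$ integer pairs in $[1,x]^2$ fail to be order-dominant. The exponent is optimal, because the diagonal pairs fail.

### Two complements

The first is a short deduction from Heath-Brown's sieve lemma.

**Theorem 5.**

*(a) There is a subgroup $E\subset\mathbb Q_{>0}$ of rank at most $2$ such that the members of any finite subset of $\mathbb Q_{>0}\setminus E$ simultaneously have order $(p-1)/2$ for infinitely many $p$.*

*(b) Let $\gamma_1,\dots,\gamma_k$ be nonzero elements of a real abelian field. Suppose the conjugates of $\gamma_i$ generate a group of rank $r_i\ge1$, and $\sum 1/r_i<1/2$. Then the $-\gamma_i^2$ are simultaneous primitive roots modulo infinitely many primes.*

The second needs neither integrality nor an auxiliary prime.

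**Theorem 6.** *Let $K$ be any number field, and let $\alpha,\beta\in K^\times\setminus\mu_K$ satisfy $\mathrm N_{K/\mathbb Q}(-\alpha\beta)<0$. Then $\operatorname{ord}_P\alpha=\operatorname{ord}_P\beta$ for infinitely many $P$. This includes all totally positive pairs in fields of odd degree.*

**What is not proved.** I cannot identify or remove the exceptional groups. In particular, I do not settle a specified independent rational triple such as $2,3,5$, or order-dominance for every rational pair.

The framework of sieving $p-1$ and then using multiplicative independence is due to [GM, HB]. Passing to the fixed field of an abelian subgroup comes from Murty–Murty and [HM, MP]. The additional ideas here are a concentration argument among the primes above one rational prime (§3), and an averaging over Frobenius conditions (§4).

## 2. Tools

Besides Kummer theory, Chebotarev's theorem and the classical Bombieri–Vinogradov theorem, we use five published results.

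**(T1) Murty–Petersen [MP].** Let $L/F$ be an abelian extension of number fields, $d=[F:\mathbb Q]$, $\sigma\in\operatorname{Gal}(L/F)$, and $0<\vartheta<1/\max(2,d-2)$. Let $\pi_\sigma(x;f,b)$ count the primes of $F$ with Frobenius $\sigma$ whose norm is at most $x$ and is $b$ modulo $f$. For every $A>0$,
$$\sum_{\substack{f\le x^\vartheta\\ L\cap\mathbb Q(\mu_f)=\mathbb Q}}\ \max_{(b,f)=1}\left|\pi_\sigma(x;f,b)-\frac{\operatorname{li}x}{[L:F]\varphi(f)}\right|\ll\frac{x}{(\log x)^A}.$$
We only need $\vartheta=1/(3d)$. It is essential that this does not depend on $L$.

**(T2) The linear sieve [I], at level $z^3$.** For even $D$, put
$$V(z)=\prod_{q<z,\ q\nmid D}\Big(1-\frac1{q-1}\Big)\sim\frac{c_D}{\log z},\qquad c_D>0,$$
where $q$ runs over primes. Suppose a finite sequence of integers has $Z/\varphi(f)+r_f$ terms divisible by $f$, for each squarefree $f$ composed of primes in this product. For large $z$, the number of terms divisible by none of these primes lies between $0.8ZV(z)-R$ and $1.2ZV(z)+R$, where $R=\sum_{f\le z^3}|r_f|$.

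**(T3) Pyber [Py].** There is an absolute $c>0$ such that every group of order $n$ has an abelian subgroup of order at least $\exp(c\sqrt{\log n})$.

**(T4) Heath-Brown [HB, Lemma 1], special case.** If $16\mid v$, there is $\delta>0$ such that $\gg x/(\log x)^2$ primes $p\le x$ have the following properties. They satisfy $p\equiv-1\pmod v$, and $(p-1)/2$ is either prime or a product $q_1q_2$ of primes with $p^{1/4+\delta}\le q_1\le p^{1/2-\delta}$.

**(T5) Schinzel [S].** If $\gamma\in K^\times$ and $T^M-\gamma$ has abelian Galois group over $K$, then $\gamma^w\in K^{\times M}$.

We also use three elementary facts.

**(F1)** Suppose $\mu_m=\langle\zeta\rangle\subset F$, and $a$ is a unit at a prime $P\nmid m$ of $F$. If the Frobenius of $P$ multiplies $a^{1/m}$ by $\zeta^j$, then $\gcd(\operatorname{ind}_Pa,m)=\gcd(j,m)$. To see this, compare orders in $a^{(\mathrm NP-1)/m}\equiv\zeta^j$.

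**(F2)** Let $\ell$ be prime. If $\gamma\in K^\times\setminus K^{\times\ell}$ has an $\ell$th root in an abelian extension of $K$, then $\mu_\ell\subset K$. Indeed, that root generates a Galois extension of degree $\ell$, so $[K(\mu_\ell):K]$ divides both $\ell$ and $\ell-1$.

**(F3)** If $[K:\mathbb Q]=n$, then $\operatorname{Gal}(K(\mu_D)/K)\subset(\mathbb Z/D)^\times$ contains all $n$th powers. Indeed, its index is $[K\cap\mathbb Q(\mu_D):\mathbb Q]$, which divides $n$.

The next lemma is standard (C. R. Matthews; see also [GM]).

**Lemma 7.** *Multiplicatively independent elements $b_1,\dots,b_r\in K^\times$ generate a group of order at most $y$ modulo only $O(y^{1+1/r})$ primes. For $y=x^{1-1/r}$, this bound is $O(x^{1-1/r^2})$.*

*Proof.* At such a prime, the pigeonhole principle gives $\prod b_i^{e_i}\equiv1$ for a nonzero integer vector with $|e_i|\le y^{1/r}$. There are $O(y)$ such vectors. Each number $\prod b_i^{e_i}-1$ is nonzero and has logarithmic height $O(y^{1/r})$. It therefore has positive valuation at $O(y^{1/r})$ primes. ∎

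Given $D$, call a rational prime $p$ **$z$-sifted** if $p\nmid D$ and every prime factor of $p-1$ either divides $D$ or is at least $z$.

**Lemma 8.** *Let $L/F$, $d$ and $\sigma$ be as in (T1). Let $D$ be even and divisible by every prime ramified in $L/\mathbb Q$, and put $z=x^{1/(9d)}$. For large $x$, the number of primes of $F$ with Frobenius $\sigma$ whose norm is a $z$-sifted prime $p\le x$ lies between $1/2$ and $2$ times*
$$\frac{\operatorname{li}(x)V(z)}{[L:F]}.$$

*Proof.* Apply (T2) to the numbers $\mathrm NP-1$. If $(f,D)=1$, then $L\cap\mathbb Q(\mu_f)$ is unramified at every finite prime, so it equals $\mathbb Q$. Hence (T1) gives $R\ll x/(\log x)^3$. Primes that divide $D$ or have degree greater than one contribute $O(\sqrt x)$. ∎

## 3. Proof of Theorem 1

A completely split prime $p$ has $n$ primes above it. We show that the small prime factors of $p-1$ leave $\gg n/(\log n)^k$ of these suitable, while the large prime factors spoil fewer than that.

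Throughout, "$n$ large" refers only to $k$ and $h$. We then take $x$ large in terms of all the data.

### Step 1. A supply of primes

Put
$$M=(h!)^2\prod_{\ell\text{ prime},\ \ell-1\mid n}\ell,\qquad \rho=\prod_{i=1}^k\frac{\varphi(M/h_i)}{M}.$$
Then $M$ is even, and $v_\ell(M)>v_\ell(h_i)$ for each prime $\ell\mid M$.

The number $n$ has $n^{o(1)}$ divisors, and for $n\ge h$ all prime factors of $M$ are at most $n+1$. By Mertens' theorem, for large $n$,
$$M\le e^{\sqrt n},\qquad \rho\gg_{k,h}(\log n)^{-k}.\tag{1}$$

Let $D'$ be the product of the primes not dividing $M$ that ramify in $K$ or lie below a prime at which some $a_i$ is not a unit. Put $D=MD'$ and $\Omega=K(\mu_D)$.

For $\ell\mid D'$ we have $\ell-1\nmid n$. So there is an $n$th power $u\in(\mathbb Z/D)^\times$ with
$$u\equiv1\pmod M,\qquad u\not\equiv1\pmod\ell\quad\text{for each prime }\ell\mid D'.$$
By (F3), some $\sigma\in\operatorname{Gal}(\Omega/K)$ acts on $\mu_D$ as $u$.

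Choose an abelian subgroup $H\subset G$ as in (T3), and set
$$d=\frac n{|H|}\le ne^{-c\sqrt{\log n}},\qquad z=x^{1/(9d)},\qquad X=\frac{\operatorname{li}(x)V(z)}{[\Omega:\mathbb Q]}\asymp\frac{x}{(\log x)^2}.$$
Let $\mathcal P$ be the set of $z$-sifted primes $p\le x$ that split completely in $K$ and satisfy $p\equiv u\pmod D$.

The extension $\Omega/K^H$ is abelian. Lemma 8, applied to it and to $\sigma$, supplies at least $dX/2$ primes of $K^H$. Since $K/\mathbb Q$ is Galois, each lies above a member of $\mathcal P$. At most $d$ lie above any one member, so
$$|\mathcal P|\ge X/2.\tag{2}$$
For $p\in\mathcal P$, every prime factor of $p-1$ divides $M$ or is at least $z$.

### Step 2. The primes dividing $M$

Call a prime $P$ of $K$ **admissible** if $\gcd(\operatorname{ind}_Pa_i,M)=h_i$ for all $i$.

**Claim.** *All but at most $X/8$ members of $\mathcal P$ have at least $\rho(n-1)/2$ admissible primes above them.*

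We first show that, for each prime $\ell$, the elements $\tau a_i$ with $\tau\ne1$ remain independent in $\Omega^\times/\Omega^{\times\ell}$. Suppose instead that
$$\gamma=\prod_i\prod_{\tau\ne1}(\tau a_i)^{e_{i\tau}}=\delta^\ell,\qquad\delta\in\Omega,$$
with some $e_{i\tau}\not\equiv0\pmod\ell$. By genericity $\gamma\notin K^{\times\ell}$, so $\mu_\ell\subset K$ by (F2).

The group $\operatorname{Gal}(\Omega/\mathbb Q)$ embeds in $G\times(\mathbb Z/D)^\times$, so its subgroup $\operatorname{Gal}(\Omega/K)$ is central. Hence $K(\delta)/\mathbb Q$ is Galois. By Kummer theory, the line spanned by $\gamma$ in $K^\times/K^{\times\ell}$ is then $G$-stable. But $\tau^{-1}\gamma$ involves $a_i$ itself with nonzero exponent modulo $\ell$, and no power of $\gamma$ does. This contradicts genericity.

Now put
$$L=\Omega\big((\tau a_i)^{1/M}:\ \tau\ne1,\ 1\le i\le k\big),\qquad F=K(\mu_M),\qquad d'=[F:\mathbb Q]\le nM.$$
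The extension $L/F$ is abelian, and every prime ramified in $L/\mathbb Q$ divides $D$. The group $\operatorname{Gal}(L/\Omega)$ is a subgroup of $(\mathbb Z/M)^{k(n-1)}$. By the independence just proved, it surjects modulo each prime $\ell\mid M$, so it is the whole group.

Choose an extension $\tilde\sigma$ of $\sigma$ to $L$ uniformly at random. It multiplies $(\tau a_i)^{1/M}$ by $\zeta_M^{j_{i\tau}}$, where the $j_{i\tau}\in\mathbb Z/M$ are independent and uniform. Let $Y(\tilde\sigma)$ count the $\tau\ne1$ for which $\gcd(j_{i\tau},M)=h_i$ for all $i$. Then $Y$ is binomial with parameters $n-1$ and $\rho$. Chernoff's inequality gives
$$\Pr\big(Y<\rho(n-1)/2\big)\le e^{-\rho(n-1)/8}.\tag{3}$$

Each $p\in\mathcal P$ has $d'$ primes $\mathfrak P$ above it in $F$, and the Frobenius $\tilde\sigma$ of each extends $\sigma$. Writing $P$ for the prime of $K$ below $\mathfrak P$, we have
$$\operatorname{ind}_{\mathfrak P}(\tau a_i)=\operatorname{ind}_{\tau^{-1}P}(a_i).$$
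By (F1), at least $Y(\tilde\sigma)$ primes above $p$ are admissible. So if $p$ has fewer than $\rho(n-1)/2$ admissible primes above it, all $d'$ Frobenius elements lie in the event in (3).

Such a $p$ is also $z'$-sifted, where $z'=x^{1/(9d')}\le z$. By Lemma 8 for $L/F$, the number of these $p$ is at most
$$\frac1{d'}\,e^{-\rho(n-1)/8}\,[L:\Omega]\,\frac{2\operatorname{li}(x)V(z')}{[L:F]}
=2e^{-\rho(n-1)/8}\,\frac{V(z')}{V(z)}\,X.$$
As $x\to\infty$, the ratio $V(z')/V(z)$ tends to $d'/d\le nM$. By (1), $3nMe^{-\rho(n-1)/8}<1/8$ for large $n$. This proves the claim.

### Step 3. Prime factors of intermediate size

Put $J=\lceil(\log n)^2\rceil$ and $y=x^{n^{-1/4}}$.

**Claim.** *For all but at most $X/8$ members of $\mathcal P$, the number $p-1$ has fewer than $J$ distinct prime factors in $[z,y]$.*

Let $g$ run over the products of $J$ distinct primes in $[z,y]$. For large $n$ we have $g\le x^{1/10}$, and for large $x$ we have $(g,D)=1$. We drop the splitting condition, and apply (T2) to
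$$\{p-1:\ p\le x,\ p\equiv u\ (\mathrm{mod}\ D),\ p\equiv1\ (\mathrm{mod}\ g)\}.$$

The remainders involve the moduli $Dgf$, where $f\le z^3\le x^{1/3}$ has only prime factors below $z$. These moduli are distinct and at most $Dx^{13/30}$. By Bombieri–Vinogradov, the remainders summed over all $g$ are $o(X)$.

Since $[\Omega:\mathbb Q]\le n\varphi(D)$, the main terms sum to at most
$$\frac{2\operatorname{li}(x)V(z)}{\varphi(D)}\sum_g\frac1{\varphi(g)}
\le\frac{2nX}{J!}\Big(\sum_{z\le q\le x}\frac1{q-1}\Big)^J
\le 2nX\Big(\frac{2e\log n}{J}\Big)^J.$$
Here we used that the sum over primes $q$ is $\log(9d)+o(1)\le2\log n$. For large $n$, the last expression is at most $2ne^{-J}X<X/10$. This proves the claim.

### Step 4. Large prime factors spoil few primes above $p$

The $kn$ conjugates $\tau a_i$ are multiplicatively independent. Discard $p$ if, for some $r\le9d$, some $r$ of them generate a group of order at most $x^{1-1/r}$ modulo a prime above $p$. By Lemma 7, this discards $O(x^{1-1/(9d)^2})=o(X)$ primes.

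After also removing the exceptions in Steps 2 and 3, at least $X/5$ members of $\mathcal P$ remain, by (2). Fix one of them, $p$, and a prime $P$ above it.

Let $q\ge z$ be a prime factor of $p-1$, and put $r=\lceil\log x/\log q\rceil\le9d$. The nonzero $q$th powers modulo $P$ form a group of order at most $x^{1-1/r}$. So at most $r-1$ of the elements $\tau a_i$ are $q$th powers modulo $P$. Since $\operatorname{ind}_P(\tau a_i)=\operatorname{ind}_{\tau^{-1}P}(a_i)$, we get
$$\#\{P'\mid p:\ q\mid\operatorname{ind}_{P'}a_i\text{ for some }i\}\le\frac{\log x}{\log q}.$$

Now sum over $q$. Fewer than $J$ of these primes lie in $[z,y]$, and each contributes at most $9d$. At most $n^{1/4}$ exceed $y$, and each contributes at most $n^{1/4}$. By (1), for large $n$ the total is at most
$$9dJ+\sqrt n\le 9nJe^{-c\sqrt{\log n}}+\sqrt n<\rho(n-1)/2.$$

Hence there is an admissible $P'\mid p$ at which no $\operatorname{ind}_{P'}a_i$ has a prime factor $q\ge z$. Every prime factor of $\operatorname{ind}_{P'}a_i$ then divides $M$, and its gcd with $M$ is $h_i$. Since $v_\ell(M)>v_\ell(h_i)$ for all primes $\ell\mid M$, the index equals $h_i$. This proves Theorem 1. ∎

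### Examples of generic tuples

Let the $a_i$ be algebraic integers. Suppose that for each $i$ some prime $r_i$, unramified in $K$, divides $\mathrm Na_i$ exactly once and divides no other $\mathrm Na_j$.

Then $a_i$ is divisible by exactly one prime $\mathfrak r_i$ above $r_i$. This prime has degree one, so $r_i$ splits completely. The matrix of valuations $v_{\tau\mathfrak r_i}(\tau'a_j)$ is the identity, and the tuple is generic.

A given completely split prime $r$ serves as $r_i$ for a proportion $\frac nr(1-\frac1r)^{kn}$ of the tuples modulo $r^2$. These proportions have divergent sum. By the Chinese remainder theorem, generic tuples have density one in $\mathcal O_K^k$.

Finally, let $r$ be an odd prime and $\zeta=e^{2\pi i/r}$. The conjugates $2-\zeta^j$ are pairwise coprime, since they are $1$ modulo $1-\zeta$ and their differences generate $(1-\zeta)$. Their norm $2^r-1$ is not a perfect power. Indeed, it is $3$ modulo $4$, and $t^\ell+1$ has the odd factor $(t^\ell+1)/(t+1)>1$ when $t,\ell>1$ are odd. So none of the ideals $(2-\zeta^j)$ is a perfect power, and $2-\zeta$ is generic.

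## 4. Arbitrary number fields

In this section $K$ is any number field of degree $n$, and $M$ is any positive integer divisible by all primes up to $nw+1$. We prove a stronger form of Theorem 2.

**Proposition 9.** *For each $k$ there is a finitely generated $E\subset K^\times$, of rank at most $81kn^2M^{k+4}$, with the following property. Let $a_1,\dots,a_k\in K^\times$ be units at a prime $P_0\nmid M$. Then infinitely many primes $P$ satisfy both of these conditions:*

*(a) $\mathrm NP\equiv\mathrm NP_0\pmod M$, and $\gcd(\operatorname{ind}_Pa_i,M)=\gcd(\operatorname{ind}_{P_0}a_i,M)$ for all $i$;*

*(b) for each $a_i\notin E$, every prime factor of $\operatorname{ind}_Pa_i$ divides $M$.*

We first check that Kummer conditions cannot force further small primes to divide $\mathrm NP-1$.

**Lemma 10.** *Let $m\mid M$, and let $L=K(\mu_M,b_1^{1/m},\dots,b_r^{1/m})$ with $b_i\in K^\times$. Let $D'$ be squarefree and coprime to $M$. Every $\sigma\in\operatorname{Gal}(L/K)$ has an extension to $L(\mu_{D'})$ that acts nontrivially on $\mu_\ell$ for each prime $\ell\mid D'$.*

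*Proof.* Let $\nu\in\operatorname{Gal}(L/K(\mu_M))$. If $g\in\operatorname{Gal}(L/K)$ acts on $\mu_M$ as $u_g$, then $g\nu g^{-1}=\nu^{u_g}$. Also $\nu^M=1$. The gcd of $M$ and all the $u_g-1$ divides $w$, because the roots of unity of that order lie in $K$. Hence $\nu^w$ lies in the commutator subgroup of $\operatorname{Gal}(L/K)$.

Let $\Gamma=\operatorname{Gal}(L(\mu_{D'})/K)$, and let $t\in(\mathbb Z/MD')^\times$ be $1$ modulo $M$. By (F3), some $g\in\Gamma$ acts on $\mu_{MD'}$ as $t^n$. By the first paragraph, $g^w$ agrees on $L$ with some $\kappa\in[\Gamma,\Gamma]$. Then $g^w\kappa^{-1}$ fixes $L$ and acts on $\mu_{D'}$ as $t^{nw}$.

Take any extension of $\sigma$. At each prime $\ell\mid D'$ where it acts trivially, choose $t$ modulo $\ell$ with $t^{nw}\not\equiv1$. This is possible because $\ell>nw+1$. At the other primes take $t\equiv1$. Multiplying the extension by $g^w\kappa^{-1}$ proves the lemma. ∎

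*Proof of Proposition 9.* To a datum $\Delta=(a_1,\dots,a_k;P_0)$ attach
$$m=\gcd(\mathrm NP_0-1,M),\qquad F=K(\mu_m),\qquad L_\Delta=K(\mu_M,a_1^{1/m},\dots,a_k^{1/m}).$$
The extension $L_\Delta/F$ is abelian of degree at most $M^{k+1}$. The prime $P_0$ splits completely in $F$ and is unramified in $L_\Delta$. Let $\sigma_\Delta$ be the Frobenius of a prime of $F$ above $P_0$.

Apart from finitely many, every degree one prime of $F$ with Frobenius $\sigma_\Delta$ lies above a prime $P$ satisfying (a). Indeed, the action on $\mu_M$ gives the congruence. Then $\gcd(\operatorname{ind}_Pa_i,M)=\gcd(\operatorname{ind}_Pa_i,m)$, which is determined by (F1).

We construct $E$ by iteration, starting from $E_0=\mu_K$. If the conclusion fails for $E_{j-1}$, choose a datum $\Delta_j$ for which it fails. Let $E_j$ consist of the elements of $K^\times$ having a positive power in the group generated by the entries of $\Delta_1,\dots,\Delta_j$. This group has rank at most $kj$. It is finitely generated, since it lies in a group of $S$-units.

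Call an entry of $\Delta_j$ *new* if it lies outside $E_{j-1}$. New entries taken from distinct data are multiplicatively independent, as one sees by considering the last entry occurring in a relation.

It suffices to show that the iteration cannot produce $M^{k+2}(9nM)^2$ data. Suppose it does. At least $M^{k+1}(9nM)^2$ of them have the same $m$, and hence the same $F$. Let $L$ be the compositum of their fields $L_\Delta$, and put $s=9[F:\mathbb Q]\le9nM$.

A uniformly random $\sigma\in\operatorname{Gal}(L/F)$ restricts to a given $\sigma_\Delta$ with probability at least $M^{-k-1}$. So some $\sigma$ restricts to $\sigma_\Delta$ for at least $s^2$ data. Keep these data.

Let $D'$ be the product of the primes that ramify in $L/\mathbb Q$ and do not divide $M$. Extend $\sigma$ by Lemma 10, and apply Lemma 8 to the abelian extension $L(\mu_{D'})/F$, with $D=MD'$. We obtain $\gg x/(\log x)^2$ primes $\mathfrak P$ of $F$, of prime norm $p\le x$, with Frobenius $\sigma$ on $L$. For each of them, every prime factor of $p-1$ divides $M$ or is at least $x^{1/s}$. There are fewer than $s$ prime factors of the second kind.

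For all but $O(1)$ of these primes, (a) holds for every retained datum, and therefore (b) fails. So each retained datum has a new entry that is a $q$th power modulo $\mathfrak P$, for some prime $q\mid p-1$ with $q\ge x^{1/s}$. By the pigeonhole principle, one $q$ serves for at least $s$ data.

This gives $s$ independent entries generating a group of order at most $x^{1-1/s}$ modulo $\mathfrak P$. There are finitely many choices of entries. By Lemma 7, only $O(x^{1-1/s^2})$ primes have this property, a contradiction. ∎

*Proof of Theorem 2.* Condition 1 implies condition 2 because $h_i\mid M$. Conversely, Proposition 9 gives infinitely many $P$ at which each $\operatorname{ind}_Pa_i$ is composed of primes dividing $M$ and has gcd $h_i$ with $M$. Since $v_\ell(M)>v_\ell(h_i)$ for all primes $\ell\mid M$, the index equals $h_i$. ∎

*Proof of Corollary 3.* Apply Theorem 2 with $wh$ in place of $h$. Let $U\subset(\mathbb Z/M)^k$ be the Galois group of $K(\mu_M,a_1^{1/M},\dots,a_k^{1/M})$ over $K(\mu_M)$.

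If $(e_i)$ annihilates $U$, then $\prod a_i^{e_i}$ is an $M$th power in $K(\mu_M)$. By (T5), $\prod a_i^{we_i}\in K^{\times M}$. In the torsion-free group $K^\times/\mu_K$, the independence hypothesis lets us remove the prime factors of $M$ one at a time. This gives $M\mid we_i$ for all $i$.

By duality, $U$ contains $w(\mathbb Z/M)^k$, and in particular $(wh_1,\dots,wh_k)$. Chebotarev's theorem gives infinitely many degree one primes of $K(\mu_M)$ with this Frobenius. By (F1), condition 2 of Theorem 2 holds. ∎

*Proof of Corollary 4.* Let $E_\ell$ be given by Proposition 9 with $K=\mathbb Q$, $k=2$ and $M=12\ell$.

By (F2), $\mathbb Q^\times/\mathbb Q^{\times\ell}$ injects into $\mathbb Q(\mu_M)^\times/\mathbb Q(\mu_M)^{\times\ell}$. So $\mathbb Q(\mu_\ell,\alpha^{1/\ell},\beta^{1/\ell})$ is linearly disjoint from $\mathbb Q(\mu_M)$ over $\mathbb Q(\mu_\ell)$. By the hypothesis on $\alpha$, it has an automorphism over $\mathbb Q(\mu_\ell)$ that fixes $\beta^{1/\ell}$ and moves $\alpha^{1/\ell}$.

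Chebotarev's theorem therefore gives a large prime $p_0$ such that:

* $p_0\equiv1\pmod\ell$ and $p_0\equiv3\pmod4$;
* $p_0\equiv2\pmod3$, if $\ell\ne3$;
* $\beta$ is an $\ell$th power modulo $p_0$, and $\alpha$ is not.

Proposition 9 now gives infinitely many $p$ with $\operatorname{ind}_p\alpha\mid2$ and $\ell\mid\operatorname{ind}_p\beta$. For these, $\operatorname{ord}_p\alpha>\operatorname{ord}_p\beta$.

The group $E_\ell$ contains at most $(\log x)^{O_\ell(1)}$ positive integers up to $x$, for large $x$. The set $\langle\beta\rangle\mathbb Q^{\times\ell}$ consists of at most $\ell$ classes modulo $\ell$th powers, and each contains at most $x^{1/\ell}$ such integers. Take $\ell>1/\varepsilon$. ∎

## 5. Proof of Theorem 5

**Lemma 11.** *Let $K$ be a real abelian field and $A\subset K^\times\setminus\{\pm1\}$ a finite set. Let $v$ be divisible by $16$ and by the conductor of $K$. There are infinitely many primes $p\equiv-1\pmod v$ with the following property. For each $P\mid p$, the elements $a\in A$ with $\operatorname{ord}_P(a^2)\ne(p-1)/2$ generate a group of rank at most $2$, and their squares all have the same order.*

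*Proof.* Take the primes $p\le x$ given by (T4). They split completely in $K$. By Lemma 7, we discard only $O(x^{1-4\delta/3})$ of them by requiring, at each $P\mid p$, that:

* every $a^2$ with $a\in A$ has order greater than $x^{1/2-\delta}$;
* the squares of any three independent elements of $A$ generate a group of order greater than $x^{3/4-\delta}$.

Now $\operatorname{ord}_P(a^2)$ divides $(p-1)/2$. If it is a proper divisor, the first requirement forces $(p-1)/2=q_1q_2$ and $\operatorname{ord}_P(a^2)=q_2\le x^{3/4-\delta}$. The second requirement gives the bound on the rank. ∎

*Proof of (a).* Enumerate $\mathbb Q_{>0}\setminus\{1\}$, and let $A_j$ consist of the first $j$ elements. Choose increasing primes $p_j$ by applying Lemma 11 to $A_j$, with $v$ divisible by every prime occurring in $A_j$.

By quadratic reciprocity, every $a\in A_j$ is a square modulo $p_j$. Since $(p_j-1)/2$ is odd, $a$ and $a^2$ have the same order.

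By a diagonal argument, pass to a subsequence along which, for each $a$, the statement $\operatorname{ord}_{p_j}a=(p_j-1)/2$ is eventually true or eventually false. Let $E$ consist of $1$ and those $a$ for which it is eventually false.

Any two elements of $E$ eventually lie in a common proper subgroup of the squares modulo $p_j$. Their quotient does too, so $E$ is a group. By Lemma 11, it contains no three independent elements. ∎

*Proof of (b).* Let the field have degree $n$, and apply Lemma 11 to the set of all conjugates of the $\gamma_i$. For a resulting $p$, let $b_i$ count the $P\mid p$ at which $\gamma_i^2$ fails to have order $(p-1)/2$.

Every conjugate of $\gamma_i$ fails at the same number of primes above $p$. Among $r_i$ independent conjugates, at most two fail at any given $P$. So $r_ib_i\le2n$, and $\sum b_i<n$.

At some $P\mid p$, therefore, every $\gamma_i^2$ has the odd order $(p-1)/2$. Every $-\gamma_i^2$ then has order $p-1$. ∎

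**An explicit triple.** Put $\eta=2\cos(2\pi/17)$, and let $c\in\{3,4,5\}$. The eight conjugates of $c-\eta$ all exceed $1$, so they are not units. Their differences are supported on the prime above $17$, modulo which they equal $c-2\ne0$. They are therefore pairwise coprime, and hence independent. Since $3/8<1/2$, the numbers
$$-(3-\eta)^2,\qquad-(4-\eta)^2,\qquad-(5-\eta)^2$$
are simultaneous primitive roots modulo infinitely many primes of $\mathbb Q(\eta)$.

## 6. Proof of Theorem 6

We combine the norm congruence method of [SW, JP] with a sign identity. We may assume $\alpha\ne\beta^{\pm1}$. Suppose that a finite set $S$ contains all primes at which the orders agree, and all primes at which $\alpha$ or $\beta$ is not a unit.

Fix a sufficiently divisible integer $T$. Let $\ell$ be a sufficiently large prime that splits completely in $K(\mu_T)$, so that $\ell\equiv1\pmod T$. For $P\in S$,
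$$v_P(\alpha^\ell-\beta)=\begin{cases}v_P(\beta)&\text{if }v_P(\alpha)>0,\\ \ell\,v_P(\alpha)&\text{if }v_P(\alpha)<0,\\ v_P(\alpha-\beta)&\text{if }v_P(\alpha)=0.\end{cases}$$

If $P\notin S$ divides $\alpha^\ell-\beta$, then $\ell\mid\operatorname{ord}_P\alpha$, since otherwise the two orders would agree. Hence $\mathrm NP\equiv1\pmod\ell$. So there are positive rationals $A,B$, independent of $\ell$, with
$$|\mathrm N(\alpha^\ell-\beta)|\equiv A^\ell B\equiv AB\pmod\ell.$$

Since $\ell$ splits completely in $K$, we also have $\mathrm N(\alpha^\ell-\beta)\equiv\mathrm N(\alpha-\beta)\pmod\ell$. If these two norms had opposite signs, $\ell$ would divide the numerator of the fixed positive number $AB+|\mathrm N(\alpha-\beta)|$. For large $\ell$, they therefore have the same sign.

The same argument applies to the pairs $(\alpha,\beta^{-1})$, $(\beta,\alpha)$ and $(\beta,\alpha^{-1})$. Put
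$$\Pi(t)=(\alpha^t-\beta)(\alpha^t-\beta^{-1})(\beta^t-\alpha)(\beta^t-\alpha^{-1}).$$
Then $\mathrm N\Pi(\ell)$ and $\mathrm N\Pi(1)$ have the same sign.

At each real embedding, $|\alpha|\ne1$, so $(\alpha^\ell-\beta)(\alpha^\ell-\beta^{-1})$ tends to $1$ or to $+\infty$. The same holds with $\alpha$ and $\beta$ exchanged. Thus $\mathrm N\Pi(\ell)>0$. But
$$\Pi(1)=\frac{(\alpha-\beta)^2(\alpha\beta-1)^2}{-\alpha\beta}$$
has negative norm. This is a contradiction. ∎

## References

* [GM] R. Gupta and M. R. Murty, *A remark on Artin's conjecture*, Invent. Math. 78 (1984).
* [HB] D. R. Heath-Brown, *Artin's conjecture for primitive roots*, Quart. J. Math. 37 (1986).
* [HM] M. Harper and M. R. Murty, *Euclidean rings of algebraic integers*, Canad. J. Math. 56 (2004).
* [I] H. Iwaniec, *Rosser's sieve*, Acta Arith. 36 (1980).
* [J] O. Järviniemi, *Equality of orders of a set of integers modulo a prime*, Proc. Amer. Math. Soc. 149 (2021).
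* [JP] M. Just and P. Pollack, *Variations on a theme of Schinzel and Wójcik*, arXiv (2021).
* [JPe] O. Järviniemi and A. Perucca, *Unified treatment of Artin-type problems*, Res. Number Theory 9 (2023).
* [KP] S. Konyagin and P. Pollack, *A problem in comparative order theory*, Period. Math. Hungar.
* [MP] M. R. Murty and K. L. Petersen, *A Bombieri–Vinogradov theorem for all number fields*, Trans. Amer. Math. Soc. 365 (2013).
* [N] W. Narkiewicz, *Units in residue classes*, Arch. Math. 51 (1988).
* [Po] P. Pollack, *Two variants of a theorem of Schinzel and Wójcik on multiplicative orders*.
* [Py] L. Pyber, *How abelian is a finite group?*, in The Mathematics of Paul Erdős I, Springer (1997).
* [S] A. Schinzel, *Abelian binomials, power residues and exponential congruences*, Acta Arith. 32 (1977).
* [SW] A. Schinzel and J. Wójcik, *On a problem in elementary number theory*, Math. Proc. Cambridge Philos. Soc. 112 (1992).
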